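\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{problem}[subsubsection]{Problem}

\newcommand{\PP}{\mathbb P}
\newcommand{\bbA}{\mathbb A}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\ch}{\operatorname{ch}}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}
\title{An obstruction to desingularization\\ up to local complete intersections}
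\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Lci-preserving resolutions}
By a \emph{variety} we mean an integral separated scheme of finite type over a field. A noetherian scheme is a \emph{local complete intersection}, or \emph{lci}, if all its local rings are complete intersections. The points of a variety at which this holds form an open set, its \emph{lci locus}.

An \emph{lci-preserving resolution} of a variety $X$ is a proper birational morphism of varieties $X'\to X$ such that $X'$ is lci and the morphism is an isomorphism over the lci locus of $X$. An \emph{lci compactification} of a variety $U$ is a proper lci scheme containing $U$ as a dense open subscheme. Such a scheme has no embedded points, so it is again a variety.

Do these always exist? In characteristic 0 one might expect so, since much less is asked of $X'$ than smoothness. However, Hironaka's theorem destroys the singularities we wish to keep. We show that the answer is negative, in every characteristic and even for normal varieties.

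\subsection{Neighboring classes of singularities}
For the larger class of Cohen--Macaulay singularities the answer is positive. Building on work of Faltings \cite{Faltings} and Kawasaki \cite{Kawasaki}, \v{C}esnavi\v{c}ius proved a theorem which for varieties reads as follows.

\begin{theorem}[\v{C}esnavi\v{c}ius {\cite[\S1]{Ces}}]\label{Th:CM}
Every variety $X$ admits a projective birational morphism $X'\to X$ from a Cohen--Macaulay variety which is an isomorphism over the Cohen--Macaulay locus of $X$.
\end{theorem}

He deduces that Cohen--Macaulay varieties have Cohen--Macaulay compactifications, and that proper ones have proper flat Cohen--Macaulay models over Dedekind bases. See \cite{MacBrough} for Macaulayfications which are also normal.

For the smaller class of normal crossings singularities the answer is negative, because of the monodromy around a pinch point \cite[\S8]{Kollar}. In characteristic 0 it becomes positive if one allows stacks \cite{BB,BBB}. A pinch point is a hypersurface singularity, so it causes no difficulty for our question.

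For complete intersections, curves and normal surfaces have lci-preserving resolutions, since their singular points are isolated and can be resolved one at a time. In dimension 1 there is also a positive result of Gabber, Liu and Lorenzini which needs no excellence hypothesis \cite[\S3]{GLL}. To our knowledge the question had not been decided for non-normal surfaces, or in any higher dimension.

\subsection{Lci-preserving resolutions need not exist}

\begin{theorem}\label{Th:resolution}
Let $k_0$ be any field and let $N\geq 3$. There is a geometrically integral projective $k_0$-variety of dimension $N$ which has no lci-preserving resolution. If $N\geq 5$, it can be chosen normal.
\end{theorem}

This comes from a stronger statement over fields such as $\QQ$, $\CC(a)$ and $\RR$. It applies already to surfaces, and it shows that no lower bound on the codimension of the singular locus helps.

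\begin{theorem}\label{Th:compactification}
Assume that one of the following holds:
\begin{enumerate}
\item\label{It:odd} $k$ is a field with a nontrivial discrete valuation, and $n=p-1$ for an odd prime $p$;
\item\label{It:real} $k=\RR$ and $n\in\{2,4,8\}$.
\end{enumerate}
Then there is a geometrically integral quasi-projective lci $k$-variety $U$ of dimension $n$, smooth outside a curve, which has no lci compactification.
\end{theorem}

The prime $p$ is unrelated to the characteristic of $k$. The lci analogue of \v{C}esnavi\v{c}ius's result on models fails as well, and for $n=2$ it fails for an integral curve:

\begin{corollary}\label{Cor:model}
For $k$ and $n$ as above, there is a projective lci $k(t)$-variety of dimension $n-1$ which has no proper flat lci model over $k[t]_{(t)}$.
\end{corollary}

All three statements are proven in Section \ref{Sec:proofs}.

\subsection{The nature of the obstruction}
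Our $U$ is a one-parameter family of cones over complete intersections, with one fiber missing. Its equations extend across the missing fiber, where they cut out an unwanted linear space. Riemann--Roch forces a certain Chern number of the full zero locus to be divisible by $p$, and the linear space contributes a nonzero residue. We arrange that the cone directions in the limit are defined only over extensions of degree divisible by $p$. Then no other way of filling in the fiber can replace that residue. The general statement is Theorem \ref{Th:obstruction}.

Comparing Chern numbers modulo the degrees of closed points is the idea behind Rost's degree formula \cite{Merkurjev}. Its combination with the denominators of the Todd class appears in work of Zainoulline \cite{Zainoulline}, Haution \cite{Haution}, and Esnault, Levine and Wittenberg \cite{ELW}. We use only the most elementary part of this circle of ideas, and prove it below. Our equations are built from two classical sources: the Hopf maps, and Koszul matrix factorizations \cite{BGS}.

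\section{Two small examples}\label{Sec:small}

This section is motivation, and nothing in it is used later.

\subsection{A non-reduced curve}
If nilpotents are allowed, a parity obstruction can be seen by hand.

\begin{lemma}\label{Lem:artin}
Let $R=k[t]_{(t)}$ and $K=k(t)$. There is no finite flat lci $R$-algebra $\Lambda$ with
$$\Lambda\otimes_RK\simeq K[x,y]/(xy,\ y^2+tx^2).$$
\end{lemma}
\begin{proof}
Suppose $\Lambda$ exists, and let $I$ be its nilradical. Then $\Lambda/I=R$, so $\Lambda$ is local. The complete intersection $\Lambda/t\Lambda$ has length $4$, hence embedding dimension at most $2$. Thus $I$ has two generators $u,v$, and $\Lambda=R[u,v]_{(t,u,v)}/(f,g)$. The generic fiber has embedding dimension $2$, so $f,g\in(u,v)^2$.

Since the special fiber has length $4$, the quadratic parts of $f$ and $g$ are coprime modulo $t$, and their resultant is a unit. These quadratic parts are obtained from $xy$ and $y^2+tx^2$ by $K$-linear changes of the variables and of the equations. Such changes multiply the resultant by a square. But the resultant of $xy$ and $y^2+tx^2$ is $\pm t$, which has odd valuation.
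\end{proof}

\subsection{The same equations over the complex numbers}\label{Sec:heuristic}
To pass to a reduced example, take $k=\RR$ and let $x,y$ range over $\CC=\RR^2$. The equations
$$xy=0,\qquad |y|^2+t|x|^2=0$$
are now three real quadrics in four variables. After a general perturbation of order $t^2$ they define, for small $t\ne0$, the cone over eight non-real points of $\PP^3$.

The quadrics have no common real zero besides the origin, so they induce a map $S^3\to S^2$. For $t>0$ this map is null-homotopic, since its last coordinate is positive. For $t<0$ it is homotopic to a Hopf map. Heuristically, an lci model of the family would have too few real points to let the Hopf invariant change parity. We do not make this topological argument precise. The next section replaces it by a computation with Chern numbers, which works over other fields and at other primes.

\section{A congruence for lci compactifications}\label{Sec:general}

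Throughout this section $k$ is an infinite field, $p$ is a prime, and $n\geq\max(2,p-1)$.

\subsection{Chern numbers modulo $p$}

\subsubsection{The Todd numerator}
Let $\td_n$ be the $n$-th Todd polynomial. Set
$$m_n=\prod_{\ell\text{ prime}}\ell^{\lfloor n/(\ell-1)\rfloor},\qquad \Theta=m_n\td_n.$$
Then $\Theta\in\ZZ[c_1,\dots,c_n]$ by \cite[Lemma 1.7.3]{Hirzebruch}, and $p$ divides $m_n$. For instance, if $n=2$ then $m_n=12$ and $\Theta=c_1^2+c_2$.

For a projective $k$-variety $S$ of dimension $n$ and a class $\tau\in K^0(S)$, write
$$\langle\tau,S\rangle=\deg\big(\Theta(\tau)\cap[S]\big)\in\ZZ.$$
By the projection formula, this number is unchanged if $\tau$ is pulled back along a birational morphism of projective varieties. We can therefore define it for a perfect complex $\tau$ on any proper $k$-variety $S$ of dimension $n$: pull $\tau$ back to a projective modification of $S$, where it is represented by a bounded complex of vector bundles.

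\subsubsection{Two forms of Riemann--Roch}
Let $Y$ be a proper lci $k$-variety of dimension $n$. Its cotangent complex is perfect, and we denote the dual by $T_Y$. The Riemann--Roch theorem gives $\chi(Y,\cO_Y)=\deg(\td(T_Y)\cap[Y])$, so that
\begin{equation}\label{Eq:RR}
\langle T_Y,Y\rangle=m_n\,\chi(Y,\cO_Y)\equiv0\pmod p.
\end{equation}
For projective $Y$ this is \cite[Corollary 18.3.1]{Fulton}. For proper $Y$ it follows from Khan's Riemann--Roch theorem \cite{Khan}, which identifies the Riemann--Roch class of $\cO_Y$ with $\td(T_Y)\cap[Y]$ without assuming a global embedding. A reader who wants to exclude only projective resolutions and compactifications does not need \cite{Khan}.

Next, let $M$ be a smooth projective $k$-variety of dimension $n+c$, and let $E$ be a vector bundle of rank $c$ on $M$. We have $\sum_i(-1)^i\ch(\wedge^iE^\vee)=c_c(E)\td(E)^{-1}$ by \cite[Example 3.2.5]{Fulton}. Hirzebruch--Riemann--Roch on $M$ therefore gives
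\begin{equation}\label{Eq:Koszul}
\deg\big(\Theta(T_M-E)\,c_c(E)\cap[M]\big)=m_n\sum_i(-1)^i\chi(M,\wedge^iE^\vee)\equiv0\pmod p.
\end{equation}

\subsubsection{Anisotropic schemes}
Call a $k$-scheme of finite type \emph{$p$-anisotropic} if the degree of each of its closed points is divisible by $p$. Any $k$-scheme of finite type which maps to a $p$-anisotropic scheme is $p$-anisotropic.

\begin{lemma}\label{Lem:anisotropic}
Let $S$ be a projective $k$-variety of dimension $n$, and let $\tau,\tau'\in K^0(S)$.
\begin{enumerate}
\item\label{It:vanish} If $S$ has a rational map to a projective $p$-anisotropic scheme, then $p$ divides $\langle\tau,S\rangle$.
\item\label{It:compare} If $\tau$ and $\tau'$ have the same restriction to the complement of a $p$-anisotropic closed subscheme $C\subset S$, then $\langle\tau,S\rangle\equiv\langle\tau',S\rangle\pmod p$.
\end{enumerate}
\end{lemma}
\begin{proof}
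In \eqref{It:vanish}, the number is the degree of a zero-cycle on the closure of the graph of the rational map, and this closure is $p$-anisotropic. In \eqref{It:compare}, the class $(\Theta(\tau)-\Theta(\tau'))\cap[S]$ restricts to zero in $\CH_0(S\setminus C)$. By \cite[Proposition 1.8]{Fulton} it is represented by a zero-cycle on $C$.
\end{proof}

\subsection{Degenerating cones}

\begin{definition}\label{Def:system}
A \emph{$p$-system} in variables $x=(x_1,\dots,x_n)$ and $y=(y_1,\dots,y_r)$ consists of:
\begin{enumerate}
\item forms $F(x)$ and $G(y)$ of the same degree $d_0\geq1$, defining $p$-anisotropic hypersurfaces in $\PP^{n-1}$ and $\PP^{r-1}$;
\item positive integers $e_1,\dots,e_r$ such that $G\in(y_1^{e_1},\dots,y_r^{e_r})$;
\item forms $f_i=\sum_jA_{ij}(x)\,y_j^{e_j}$ of degrees $d_i$, for $1\le i\le r$, where the matrix $A$ has entries in $k[x]$ and is invertible over $k[x][1/F]$.
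\end{enumerate}
Its \emph{defect} is the integer
$$\varepsilon=e_1\cdots e_r\cdot\Big\langle(n+r+1)[\cO(1)]-\sum_{i=0}^r[\cO(d_i)],\ \PP^n\Big\rangle.$$
\end{definition}

\subsubsection{The family attached to a system}\label{Sec:family}
Let $P=\PP^{n+r-1}$, with coordinates $(x:y)$, and let $\widehat P=\PP^{n+r}$, with coordinates $(x:y:w)$. We regard $\widehat P$ as the cone over $P$ with vertex $o=(0:0:1)$. Let $\PP^1$ have coordinates $(s:t)$. Write $0$ for the point $t=0$, and $\bbA^1$ for its complement.

Choose $\rho_i\in H^0(P\times\PP^1,\cO(d_i,1))$ for $0\le i\le r$, and set
\begin{equation}\label{Eq:family}
q_0=s^3G(y)+s^2tF(x)+t^2\rho_0,\qquad q_i=s^3f_i+t^2\rho_i\quad(1\le i\le r).
\end{equation}
These equations do not involve $w$. They define closed subschemes
$$V\subset P\times\PP^1\qquad\text{and}\qquad W\subset M:=\widehat P\times\PP^1.$$
Thus $W$ is the zero scheme of a section $q$ of the bundle $E=\bigoplus_{i=0}^r\cO(d_i,3)$ on $M$. Let $V^\circ\subset V$ and $U\subset W$ be the preimages of $\bbA^1$.

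\begin{lemma}\label{Lem:Bertini}
The $\rho_i$ can be chosen so that $U$ is a geometrically integral lci variety of dimension $n$, smooth outside the curve $\{o\}\times\bbA^1$.
\end{lemma}
\begin{proof}
On $P\times\bbA^1$ the coordinate $t$ does not vanish, so the sections $t^2\rho$ of $\cO(d_i,3)$ define an immersion into a projective space. The same is true after we add the fixed section $q_i-t^2\rho_i$ to the linear system. The possible $q_i$ form a dense open set of hyperplanes for the resulting immersion.

By Bertini's theorem \cite[Corollaire 6.11]{Jouanolou}, a general hyperplane section of a smooth, geometrically irreducible, locally closed subvariety of dimension at least $2$ is again smooth and geometrically irreducible. Since $k$ is infinite and $n\geq2$, we can choose $\rho_0,\dots,\rho_r$ in turn so that $V^\circ$ is smooth and geometrically irreducible of dimension $n-1$.

The complement of $\{o\}\times\bbA^1$ in $U$ is a line bundle over $V^\circ$, so it is smooth and geometrically irreducible of dimension $n$. Since $U$ is cut out by $r+1$ equations in a smooth variety of dimension $n+r+1$, each of its geometric components has dimension at least $n\ge2$. In particular, none lies in $\{o\}\times\bbA^1$. Hence $U$ is geometrically irreducible of dimension $n$, and it is lci. Being Cohen--Macaulay and generically smooth, it is geometrically reduced.
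\end{proof}

We fix such a choice from now on.

\subsubsection{The missing fiber}
Let $B\subset P$ and $\widehat B\subset\widehat P$ be the subschemes defined by $F(x)=G(y)=0$. We view them inside the fibers over $0$.

\begin{lemma}\label{Lem:fiber}\hfill
\begin{enumerate}
\item\label{It:B} The scheme $B$ is $p$-anisotropic.
\item\label{It:extra} At each point of $W\setminus\widehat B$ lying over $0$, the ideal of $W$ in $M$ is $(t,y_1^{e_1},\dots,y_r^{e_r})$.
\item\label{It:limit} The closure $\overline{V^\circ}$ of $V^\circ$ meets the fiber over $0$ only at points of $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
The open subsets $x\neq0$ and $y\ne0$ cover $B$, and they map to the hypersurfaces $F=0$ and $G=0$ respectively. This proves \eqref{It:B}.

Let $z$ be a point as in \eqref{It:extra}. The equation $q_0=0$ shows that $G$ vanishes at $z$. Hence $F$ does not, and $A$ is invertible at $z$. Dehomogenize, with $s=1$, and compute in $\cO_{W,z}$. The equations $q_1=\dots=q_r=0$ give $y_j^{e_j}\in(t^2)$ for all $j$, and therefore $G\in(t^2)$. The equation $q_0=0$ now has the form $t(F+th)=0$ for some $h$. Since $F+th$ is a unit, we get $t=0$, and then $y_j^{e_j}=0$. Conversely, every $q_i$ lies in $(t,y_1^{e_1},\dots,y_r^{e_r})$. This proves \eqref{It:extra}.

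The same computation applies to a point $z\in V\setminus B$ over $0$. It shows that $t$ vanishes on a neighborhood of $z$ in $V$, so $z$ is not in the closure of $V^\circ$. This proves \eqref{It:limit}.
\end{proof}

\subsection{The obstruction}

\begin{theorem}\label{Th:obstruction}
Let $U$ be the variety attached to a $p$-system. If $U$ has an lci compactification, then the defect $\varepsilon$ of the system is divisible by $p$.
\end{theorem}
\begin{proof}
Let $X$ be the closure of $U$ in $M$. Let $Z\simeq\PP^n$ be the linear space $t=y_1=\dots=y_r=0$ in $M$. Set $T=[T_M]-[E]\in K^0(M)$.

\emph{We decompose the top Chern class of $E$.} Let $\zeta\in\CH_n(W)$ be the localized top Chern class of the section $q$. By \cite[Proposition 14.1]{Fulton}, it pushes forward to $c_{r+1}(E)\cap[M]$, and it restricts to the fundamental cycle on any open subscheme of $W$ of pure dimension $n$.

By Lemmas \ref{Lem:Bertini} and \ref{Lem:fiber}\eqref{It:extra}, $W\setminus\widehat B$ is such an open subscheme. Its components are $U$, with multiplicity $1$, and $Z\setminus\widehat B$, with multiplicity $e_1\cdots e_r$. The latter is nonempty because $F\ne0$. Consequently
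$$\zeta=[X]+e_1\cdots e_r\,[Z]+\sum_\alpha b_\alpha[S_\alpha],$$
where $b_\alpha\in\ZZ$ and the $S_\alpha$ are $n$-dimensional subvarieties of $\widehat B$.

\emph{We compute the Chern number of $X$.} No $S_\alpha$ is reduced to the vertex, so projection from the vertex is a rational map from $S_\alpha$ to $B$. By Lemmas \ref{Lem:fiber}\eqref{It:B} and \ref{Lem:anisotropic}\eqref{It:vanish}, $p$ divides $\langle T,S_\alpha\rangle$. By the Euler sequence,
$$T|_Z=(n+r+1)[\cO(1)]-\sum_{i=0}^r[\cO(d_i)],$$
so $e_1\cdots e_r\langle T,Z\rangle=\varepsilon$. The congruence \eqref{Eq:Koszul} becomes
\begin{equation}\label{Eq:X}
\langle T,X\rangle\equiv-\varepsilon\pmod p.
\end{equation}

\emph{We compare $X$ with an lci compactification $Y$.} By Chow's lemma there is a birational morphism $Y'\to Y$ from a projective variety. The identity of $U$ and the projection from the vertex give a rational map from $Y'$ to $X\times\overline{V^\circ}$. Let $\Gamma$ be the closure of its graph. It is a projective variety with morphisms
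$$g\colon\Gamma\to X,\qquad h\colon\Gamma\to Y,\qquad \pi\colon\Gamma\to\overline{V^\circ},$$
of which the first two are birational.

Let $C=\Gamma\setminus g^{-1}(U)$, with its reduced structure. Since $U$ is the preimage of $\bbA^1$ in $X$, the set $C$ is the fiber of $\Gamma\to X\to\PP^1$ over $0$. The maps $\Gamma\to\PP^1$ induced by $g$ and $\pi$ agree generically, hence everywhere. By Lemma \ref{Lem:fiber}\eqref{It:limit}, $\pi$ maps $C$ into $B$. Thus $C$ is $p$-anisotropic.

On $g^{-1}(U)$, the morphism $h$ equals $g$ followed by the inclusion $U\subset Y$, because the two agree generically and $Y$ is separated. Moreover $q$ is a regular section along $U$, so the cotangent complex of $U$ is $[E^\vee|_U\to\Omega_M|_U]$, and $T_Y|_U=T_U$ has class $T|_U$. It follows that $h^*T_Y$ and $g^*T$ have the same class on $\Gamma\setminus C$. Lemma \ref{Lem:anisotropic}\eqref{It:compare} and \eqref{Eq:X} give
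$$\langle T_Y,Y\rangle=\langle h^*T_Y,\Gamma\rangle\equiv\langle g^*T,\Gamma\rangle=\langle T,X\rangle\equiv-\varepsilon\pmod p.$$
The left hand side is divisible by $p$, by \eqref{Eq:RR}.
\end{proof}

\section{Systems with nonzero defect}\label{Sec:examples}

\subsection{The prime 2 and the Hopf maps}
Let $k=\RR$ and $n\in\{2,4,8\}$. Identify $\RR^n$ with the complex numbers, the quaternions or the octonions. Take
$$r=n,\qquad F=|x|^2,\qquad G=|y|^2,\qquad e_1=\dots=e_n=1,$$
and let $f_1,\dots,f_n$ be the coordinates of the product $xy$. For $n=2$ these are the equations of Section \ref{Sec:heuristic}.

\begin{proposition}\label{Prop:Hopf}
This is a $2$-system with odd defect.
\end{proposition}
\begin{proof}
The quadrics $F=0$ and $G=0$ have no real points, so they are $2$-anisotropic. The matrix $A$ is left multiplication by $x$. The identity $\bar x(xy)=|x|^2y$ shows that it is invertible once $F$ is inverted.

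All the degrees $d_i$ equal $2$. If $H$ is the hyperplane class of $\PP^n$, the class in Definition \ref{Def:system} has total Chern class $(1+H)^{2n+1}(1+2H)^{-n-1}$. As $n$ is a power of $2$ and $H^{2n}=0$, this is congruent to $1+H$ modulo $2$. Since $\Theta$ has integer coefficients, $\varepsilon\equiv\langle\cO(1),\PP^n\rangle\pmod 2$. The last number is $m_n$ times the coefficient of $z^n$ in
$$\frac z{1-e^{-z}}=1+\frac z2+\frac{z^2}{12}-\frac{z^4}{720}+\frac{z^6}{30240}-\frac{z^8}{1209600}+\cdots.$$
We have $m_2=12$, $m_4=720$ and $m_8=3628800$, so it equals $1$, $-1$ and $-3$ respectively.
\end{proof}

\subsection{Odd primes and Koszul factorizations}
Now let $p$ be odd and $n=p-1$. Let $k$ be a field with a nontrivial discrete valuation, and let $a$ be a uniformizer. Note that $k$ is infinite.

\subsubsection{Anisotropic forms}
We recall a standard source of such forms.

\begin{lemma}\label{Lem:diagonal}
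Let $d$ be a power of $p$ and let $l\le d$. The hypersurface $\sum_{i=1}^la^iz_i^d=0$ in $\PP^{l-1}$ is $p$-anisotropic.
\end{lemma}
\begin{proof}
Suppose it has a point over an extension $k'$ of degree prime to $p$. Let $\widehat k$ be the completion of $k$. Some residue field $k''$ of $k'\otimes_k\widehat k$ has degree prime to $p$ over $\widehat k$, and so its ramification index $\nu$ is prime to $p$. For $z_i\in k''$ nonzero, the normalized valuation of $a^iz_i^d$ is congruent to $\nu i$ modulo $d$. Thus the nonzero terms of the sum have distinct valuations, and the sum vanishes only if all $z_i$ do. This is a contradiction.
\end{proof}

\subsubsection{The equations}\label{Sec:Koszul}
Let $v_1,\dots,v_n$ be a basis of $k^n$, and let $v_I$, for $I\subset\{1,\dots,n\}$, be the induced basis of the exterior algebra. Write $\lambda_i$ for exterior multiplication by $v_i$ and $\iota_i$ for contraction with the dual basis vector. Set
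$$F_0=\sum_{i=1}^na^ix_i^p,\qquad \delta=\sum_{i=1}^n\big(x_i\lambda_i+a^ix_i^{p-1}\iota_i\big).$$
The operator $\delta$ exchanges the even and odd parts of the exterior algebra over $k[x]$, and $\delta^2=F_0$. Both parts have rank $r=2^{n-1}$.

To obtain homogeneous equations, define positive integers
$$\gamma(j)=j+p\Big\lfloor\frac{n-j}2\Big\rfloor\qquad(0\le j\le n).$$
Since $n$ is even, for even $j$ we have
\begin{equation}\label{Eq:gamma}
\gamma(j)=1+\gamma(j-1)\quad\text{if }j>0,\qquad \gamma(j)=(p-1)+\gamma(j+1)\quad\text{if }j<n.
\end{equation}
Take one variable $y_I$ for each subset $I$ of odd size, and set $e_I=\gamma(|I|)$. Define $f_J$, for $J$ of even size, by
$$\sum_{|J|\text{ even}}f_J\,v_J=\delta\Big(\sum_{|I|\text{ odd}}y_I^{e_I}v_I\Big).$$
By \eqref{Eq:gamma}, $f_J$ is a form of degree $\gamma(|J|)$.

Finally, let $d_0$ be a power of $p$ which is at least $r$ and at least every $e_I$. Number the variables $y_I$ as $y_1,\dots,y_r$, and set
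$$F=F_0^{d_0/p},\qquad G=\sum_{j=1}^ra^jy_j^{d_0}.$$
For $p=3$ we may take $d_0=3$. The equations \eqref{Eq:family} are then, with $s=1$ and up to constant factors and terms of order $t^2$,
$$y_1^3+ay_2^3+t(x_1^3+ax_2^3),\qquad x_1^2y_1+ax_2^2y_2,\qquad x_1y_2-x_2y_1.$$

\begin{proposition}\label{Prop:Koszul}
The data of Section \ref{Sec:Koszul} form a $p$-system whose defect is prime to $p$.
\end{proposition}
\begin{proof}
The hypersurfaces $F=0$ and $G=0$ are $p$-anisotropic by Lemma \ref{Lem:diagonal}. Since $d_0\geq e_I$ for all $I$, the form $G$ lies in the ideal generated by the $y_I^{e_I}$. The matrix $A$ is that of $\delta$ on the odd part, and its inverse is given by $\delta/F_0$. So we have a $p$-system.

\emph{We identify $\Theta$ modulo $p$.} Let $\sigma_j$ be the $j$-th power sum of the Chern roots, and let $\mathsf B_j$ be the Bernoulli numbers. Then
$$\td=\exp\Big(\sum_{j\geq1}\beta_j\sigma_j\Big),\qquad \beta_1=\frac12,\qquad \beta_j=-\frac{\mathsf B_j}{j\cdot j!}\quad(j\geq2).$$
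By the von Staudt--Clausen theorem, $\beta_j$ is $p$-integral for $j<n$, while $\beta_n$ has $p$-adic valuation $-1$. The factorials which the exponential contributes in degree $n=p-1$ are prime to $p$. Hence $\td_n-\beta_n\sigma_n$ has $p$-integral coefficients as a polynomial in the Chern classes. As $p$ divides $m_n$ exactly once, $\Theta$ is congruent modulo $p$ to a unit times $\sigma_n$.

\emph{We evaluate.} We have $\gamma(j)\equiv j\pmod p$, and $0\le j\le p-1$. So all the $e_I$ are prime to $p$. The degrees $\gamma(|J|)$ are prime to $p$ for the $r-1$ nonempty sets $J$, while $\gamma(0)$ and $d_0$ are divisible by $p$. The class $\sigma_n$ is additive, so its degree on the class in Definition \ref{Def:system} is
$$(n+r+1)-d_0^{\,p-1}-\sum_{|J|\text{ even}}\gamma(|J|)^{p-1}\equiv(n+r+1)-(r-1)=p+1\pmod p.$$
Both factors of $\varepsilon$ are therefore prime to $p$.
\end{proof}

\subsection{Proofs of the main results}\label{Sec:proofs}

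\begin{proof}[Proof of Theorem \ref{Th:compactification}]
Take the system of Proposition \ref{Prop:Koszul} in case \eqref{It:odd}, and that of Proposition \ref{Prop:Hopf} in case \eqref{It:real}. The variety $U$ of Lemma \ref{Lem:Bertini} has no lci compactification by Theorem \ref{Th:obstruction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:model}]
The morphism $U\to\bbA^1$ is projective and surjective. Its generic fiber is a projective lci variety of dimension $n-1$ over $k(\PP^1)=k(t)$, where we put $s=1$. Suppose this fiber has a proper flat lci model over $\cO_{\PP^1,0}=k[t]_{(t)}$. The model spreads out to a proper flat scheme over a neighborhood $O$ of $0$ in $\PP^1$. After shrinking $O$, this scheme is lci, and it is isomorphic to $U$ over $O\setminus\{0\}$. Gluing it to $U$ gives an lci scheme which is proper over $\PP^1$, and in which $U$ is dense by flatness. This contradicts the choice of $U$.
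\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:resolution}]
Let $n=2$ if $N\le4$, and $n=4$ if $N\geq5$. The function field $k$ of $\PP^{N-n}_{k_0}$ has a nontrivial discrete valuation. Let $U$ be the $k$-variety given by Theorem \ref{Th:compactification}\eqref{It:odd} with $p=n+1$.

Embed $U$ in some $\PP^l_k$, and let $\cX$ be its closure in $\PP^l_{k_0}\times\PP^{N-n}_{k_0}$. This is a projective $k_0$-variety of dimension $N$, and $U$ is a dense open subscheme of the generic fiber of $\cX\to\PP^{N-n}_{k_0}$. If $n=4$, then $U$ is normal by Serre's criterion, and we replace $\cX$ by its normalization, which does not change $U$. In both cases $\cX$ is geometrically integral, since the field extensions $k(U)/k$ and $k/k_0$ are regular.

The local rings of $U$ are local rings of $\cX$, so $U$ lies in the lci locus of $\cX$. If $\cX'\to\cX$ were an lci-preserving resolution, the generic fiber of $\cX'\to\PP^{N-n}_{k_0}$ would be a proper lci $k$-variety containing $U$ as a dense open subscheme. No such variety exists.
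\end{proof}

\subsection{What the method leaves open}
The argument needs points of degree divisible by $p$. Over an algebraically closed field we obtained them by passing to a generic fiber. This costs one dimension, and it uses a fibration which an arbitrary compactification need not respect.

\begin{problem}
Does every complex surface have an lci-preserving resolution? Does every complex lci variety have an lci compactification?
\end{problem}

Extracting a $p$-th root of $t$ multiplies the multiplicity of $Z$ by $p$, and our congruence then gives no information. So stacks may help here, as they do for normal crossings.

\begin{problem}
In characteristic 0, does every variety have an lci-preserving resolution by a Deligne--Mumford stack?
\end{problem}

Finally, we applied Riemann--Roch over a ground field. We have not proven the analogue of Corollary \ref{Cor:model} in mixed characteristic.

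\end{document}
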